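# A Beale–Kato–Majda criterion for the free boundary Euler equations with no curvature or Hölder bound on the surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider smooth solutions of the incompressible Euler equations with a free surface and no surface tension, in any dimension, for droplets and for layers of finite depth. We prove that a solution continues as long as the vorticity and the tangential gradient of the surface velocity lie in $L^1_tL^\infty_x$, the Taylor sign condition holds, and the domain does not degenerate. No bound on the curvature or on any Hölder norm of the normal is assumed. For irrotational flows the Taylor condition is not needed either.

## 1. Introduction

Let $d\ge2$ and $D_t=\partial_t+v\cdot\nabla$. We study
$$D_tv=-\nabla p-ge_d,\qquad \operatorname{div}v=0\ \text{ in }\Omega_t\subset\mathbb R^d,\qquad p=0\ \text{ on }\Gamma_t,$$
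where the free surface $\Gamma_t$ moves with the fluid. There are two settings.

* **Droplet.** $\Omega_t$ is bounded and connected, and $\Gamma_t=\partial\Omega_t$. Passing to a falling frame, we take $g=0$.
* **Layer.** $\Omega_t=\{0<x_d<\eta(t,x')\}$, $\Gamma_t$ is the graph of $\eta$, $g>0$, and $v_d=0$ on the bottom.

Write $\omega_{ij}=\partial_iv_j-\partial_jv_i$ for the vorticity, $n$ for the outer normal, $\nabla_\Gamma$ for the tangential gradient, and $a=-\partial_np$ for the Taylor coefficient.

A solution is *smooth* on a time interval if:

* $\Omega_0$ is smooth and the flow maps $X(t,\cdot):\overline{\Omega}_0\to\overline\Omega_t$ are diffeomorphisms;
* $X(t,y)-y$ is smooth in $t$ with values in every $H^k(\Omega_0)$;
* $\inf_{\Gamma_t}a>0$ at each time.

For the layer we require the same regularity of $\eta-1$ and $(p+g(x_d-1))\circ X$, and $\inf\eta>0$ at each time.

### Known results

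Craig and Wayne [CW] asked which pointwise bounds keep a smooth solution smooth.

**Wang, Zhang, Zhao and Zheng** [WZZZ, Theorem 1.2] treat the layer. They assume lower bounds on $a$ and on the depth. They also assume bounds, uniform in time, on $\|v\|_{W^{1,\infty}}$ and on the mean curvature in $L^2\cap L^q$, $q>2(d-1)$.

**Ginsberg** [G] gave a vorticity criterion for three-dimensional droplets. It requires a bounded second fundamental form, $L^2_tL^\infty$ bounds on $\omega$ and $\nabla v|_{\Gamma_t}$, and an $L^1_tL^\infty$ bound on $\partial_nD_tp$.

The strongest general result known to me is that of **Ifrim, Pineau, Tataru and Taylor** [IPTT]. A droplet that stays away from self-intersection and satisfies $a\ge c>0$ continues past $T$ if, for some $\epsilon>0$,
$$\sup_{t<T}\big(\|v\|_{C^{1/2+\epsilon}}+\|\Gamma_t\|_{C^{1,\epsilon}}\big)+\int_0^T\big(\|v\|_{W^{1,\infty}(\Omega_t)}+\|\Gamma_t\|_{C^{1,1/2}}\big)dt<\infty. \tag{1.1}$$

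For irrotational flows there are further criteria [WZ, dP], including scale-invariant ones in two dimensions [AIT, Ag]. The criterion of [Ag] needs no Taylor condition. Each of these assumes control of a norm of the surface beyond its slope.

### The new result

**Theorem.** *Let $T<\infty$. A smooth droplet or layer solution on $[0,T)$ extends to a smooth solution on $[0,T]$ if and only if the following three conditions hold.*

**(V)** $\displaystyle\int_0^T\Big(\|\omega\|_{L^\infty(\Omega_t)}+\|\nabla_\Gamma v\|_{L^\infty(\Gamma_t)}\Big)dt<\infty.$

**(T)** *Either $\inf_{t<T}\inf_{\Gamma_t}a>0$, or $\omega\equiv0$.*

**(G)** *For the droplet: $\inf_{t<T}|X(t,y)-X(t,y')|>0$ for any two distinct $y,y'\in\Gamma_0$. For the layer: $\inf\eta>0$ and $\sup|\nabla\eta|<\infty$ on $[0,T)\times\mathbb R^{d-1}$.*

The solution then continues past $T$ in $H^s$, for any $s>d/2+1$, by the local existence theorems of [IPTT] and [WZZZ].

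Compared with (1.1), both surface norms and the uniform Hölder bound on $v$ are removed. In the interior, the Lipschitz norm is replaced by the vorticity, as in [BKM]. The integral in (V) is invariant under separate rescalings of space and time.

Compared with [WZZZ], the curvature hypothesis is removed and boundedness in time is relaxed to integrability. The slope condition in (G) only excludes overturning. As in [WZZZ], it follows from the transport equation for $\nabla\eta$ when the trace $v(t,x',\eta(t,x'))$ has its $x'$-gradient in $L^1_tL^\infty$.

In particular, a smooth irrotational droplet can break down only by self-contact or by divergence of $\int\|\nabla_\Gamma v\|_\infty dt$. Self-contact does occur [CS].

The theorem concerns smooth solutions, as does the question of [CW]. The criterion (1.1) also covers solutions that are only $H^s$, $s>d/2+1$. I make no claim about those.

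### Method and credits

A surface particle has acceleration $an$. Averaging this in time shows that the velocity controls the regularity of $n$ (§2). After bounding $\nabla v$ in the interior (§3), we show that a quantity $M$ controlling $\nabla p$ enters its own growth rate only through $\log M$, and so stays bounded (§§4–5). We then propagate regularity in time, using finite differences, and deduce regularity in space (§§6–8).

I borrow the logarithmic inequality of [BKM], the good unknown of [Al], the boundary energy of [CL], the use of Cauchy's invariants as in [KTV], and the decreasing regularity index of [BC]. The exponent $1/4$ in Lemma 2.1 is that of the control norm in [AIT].

Necessity of the three conditions is clear. Sections 2–8 prove sufficiency for the droplet, and §9 treats the layer. Constants $C,c>0$ may depend on the solution and on $T$. They do not depend on $t$ or on the auxiliary parameters $t_0,t^*,r,h,\varepsilon$.

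## 2. The velocity controls the surface

Put $b_0(t)=\|\nabla_\Gamma v\|_{L^\infty(\Gamma_t)}$. For $e$ tangent to $\Gamma_0$ we have $|\partial_t\partial_eX|\le b_0|\partial_eX|$. The normal $n(t,y)$ at $X(t,y)$ satisfies $|\partial_tn|\le b_0$.

So the differentials of $X(t)|_{\Gamma_0}$ are uniformly bounded and uniformly nondegenerate. They converge uniformly as $t\to T$, and hence are equicontinuous in $y$. This gives $|X(t,y)-X(t,y')|\ge c|y-y'|$ for nearby $y,y'\in\Gamma_0$. For the remaining pairs it follows from (G) by compactness, since the infimum in (G) is continuous in $(y,y')$.

Thus the domains $\Omega_t$ have bounded diameter and are **uniformly $C^1$**. This means that for each $\epsilon>0$ there is $R>0$ with the following property. In any ball of radius $R$ centred on $\Gamma_t$, the domain is one side of an $\epsilon$-Lipschitz graph over the tangent plane.

Let $H(t)$ be the $C^{1/4}$ seminorm of $n$ on $\Gamma_t$.

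**Lemma 2.1.** *If $t^*<T$ and $a\ge a_*>0$ on $[0,t^*]$, then $\int_0^{t^*}H^2dt\le C(1+a_*^{-2})$.*

*Proof.* For small dyadic $\tau$ set
$$\theta(t,\tau)=\sup_{|y-y'|\le\tau^2}|n(t,y)-n(t,y')|.$$
Then $H^2\le C+C\sum_\tau\theta^2/\tau$.

Let $J\subset[0,t^*]$ be an interval of length $\tau$ containing $t$, and let $\beta=\int_Jb_0$. Choose $0\le\chi\in C_c^\infty(J)$ with $\int\chi=1$ and $|\chi'|\le C\tau^{-2}$. Since $X_{tt}=an$ on $\Gamma_0$,
$$m(y):=\int\chi\,an\,ds=-\int\chi'X_t\,ds .$$
The second expression gives $|m(y)-m(y')|\le C\beta$ for $|y-y'|\le\tau^2$. The first gives $|m-\bar a\,n(t,\cdot)|\le\bar a\beta$, where $\bar a=\int\chi a\ge a_*$.

If $\beta\le1/2$, it follows that $|m|\ge a_*/2$ and $\big|m/|m|-n(t,\cdot)\big|\le2\beta$. Therefore
$$\theta(t,\tau)\le C(1+a_*^{-1})\beta.$$
This also holds for $\beta>1/2$, because $\theta\le2$.

Let $\mu$ be the measure $b_0\,dt$ on $[0,t^*]$ plus unit masses at $0$ and $t^*$. Use the last bound on each side of $t$, or $\theta\le2$ if the interval leaves $[0,t^*]$. This gives
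$$\theta(t,\tau)^2\le C(1+a_*^{-2})\,\mu([t-\tau,t])\,\mu([t,t+\tau]).$$
By Fubini's theorem,
$$\sum_\tau\frac1\tau\int\mu([t-\tau,t])\mu([t,t+\tau])\,dt\le\iint_{s<s'}\ \sum_{\tau\ge(s'-s)/2}\frac{s'-s}{\tau}\,d\mu\,d\mu\le4\mu(\mathbb R)^2.\qquad\square$$

## 3. The interior Lipschitz bound

Let $\delta(x)=\operatorname{dist}(x,\Gamma_t)$, let $\bar x$ denote a nearest boundary point, and let $B_x=B(x,\delta(x))$. Multiples of $B_x$ are concentric. We use $\Delta v_j=\partial_i\omega_{ij}$ and the conservation of $\|v\|_{L^2}$.

**Lemma 3.1.** $\operatorname{osc}_{\frac34B_x}v\le C\delta(x)(1+b_0+\|\omega\|_\infty)$.

*Proof.* Let $\beta=\sup|v(x)-v(\bar x)|/\delta(x)$, the supremum being over all $x$ and all nearest points $\bar x$. For $z\in\Omega_t$ within a fixed small distance of $\bar x$,
$$|v(z)-v(\bar x)|\le\beta\delta(z)+Cb_0|z-\bar x|. \tag{3.1}$$
Interior estimates give $|v|\le C_\epsilon(1+\|\omega\|_\infty)$ on $\{\delta\ge\epsilon\}$. So it suffices to bound $\beta/(1+b_0+\|\omega\|_\infty)$.

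Suppose this ratio tends to infinity along times $t_k$. Pick $x_k$ with $|v(x_k)-v(\bar x_k)|\ge\beta_k\delta_k/2$, where $\delta_k=\delta(x_k)$.

If $\delta_k\ge4\epsilon$ along a subsequence, insert the point of $[\bar x_k,x_k]$ at distance $\epsilon$ from $\bar x_k$. We get $2\epsilon\beta_k\le\epsilon\beta_k+C_\epsilon(1+\|\omega\|_\infty)$, which is impossible. Hence $\delta_k\to0$.

After rotation, consider
$$v_k(z)=\frac{v(\bar x_k+\delta_kz)-v(\bar x_k)}{\beta_k\delta_k}.$$
The domains of these fields converge to $\{z_d>0\}$. The fields are divergence free, and their curls tend to zero uniformly.

By (3.1) and interior $W^{1,q}$ estimates, a subsequence converges locally uniformly. The limit $v_\infty$ is divergence free and curl free, with $|v_\infty(z)|\le z_d$ and $|v_\infty(e_d)|\ge1/2$. It is harmonic, so odd reflection and Liouville's theorem give $v_\infty=z_d\,w$ for a constant vector $w$. Zero divergence and curl force $w=0$, a contradiction. $\square$

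**Proposition 3.2.** *The function $b(t):=1+\|\nabla v\|_{L^\infty(\Omega_t)}$ is in $L^1(0,T)$, and $\omega$ is bounded.*

*Proof.* Put $k(x,x')=\max(1,\delta(x)/|x-x'|)^{1/2}$ and
$$W(t)=3+\|\omega\|_\infty+\sup_{x\ne x'}k(x,x')|\omega(x)-\omega(x')|.$$
When $\frac34B_x$ is rescaled to unit size, $\omega$ has $C^{1/2}$ norm at most $CW$ there. Apply the interior Schauder estimate and the logarithmic estimate obtained by cutting the singular integral at radius $W^{-2}$. With Lemma 3.1 they give
$$k(x,x')|\nabla v(x)-\nabla v(x')|\le C(b+W),\qquad b\le C(1+b_0+\|\omega\|_\infty\log W). \tag{3.2}$$

Along trajectories $|\frac d{dt}\log\delta|\le b$ almost everywhere, because $[x,\bar x]\subset\overline\Omega_t$. Likewise $|\frac d{dt}\log|x-x'||\le b$ while $x'\in B_x$. Hence $|\frac d{dt}\log k|\le b$.

The equation $D_t\omega=-(\nabla v)^T\omega-\omega\nabla v$ now gives
$$W(t)\le W(0)+C\int_0^t\big(bW+\|\omega\|_\infty(b+W)\big)\le W(0)+C\int_0^tbW.$$
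So $\log W\le C+C\int_0^tb$. Insert this in (3.2) and apply Gronwall's inequality, using (V). $\square$

In particular the maps $X(t)$ are uniformly bi-Lipschitz on $\overline\Omega_0$. We set
$$\mathcal B=b+H^2 .$$

## 4. Pressure estimates at a fixed time

We drop $t$ from the notation. Let $\varphi$ be the torsion function, defined by $-\Delta\varphi=1$ in $\Omega$ and $\varphi|_\Gamma=0$. For $0\le r\le1/2$ define
$$M=2+\sup_\Omega\Big(\frac\varphi\delta+\frac\delta\varphi+\frac{|p|}\varphi\Big),\qquad K_r=1+\sup_\Omega\frac{|p|}{\varphi+r}\le M .$$
By smoothness and Hopf's lemma, $M$ is bounded on compact subintervals of $[0,T)$. Write $\langle f\rangle_q(x)$ for the $L^q$ average of $f$ over $\frac12B_x$.

For some $\alpha>0$, and with constants independent of $M$,
$$c\delta^2\le\varphi\le C,\qquad \varphi(z)\le C\big(\delta(z)/\delta(x)\big)^\alpha\varphi(x)\quad\text{for }z\in\Omega\cap2B_x. \tag{4.1}$$
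The first bounds follow by comparison with balls.

For the last bound, suppose first that $R=\delta(x)$ is small. In $\Omega\cap B(\bar x,CR)$, write $\varphi$ as the torsion function of that set plus a harmonic function $h\ge0$. By the boundary Hölder estimate in Lipschitz domains, the two parts are at most $C(\delta(z)/R)^\alpha$ times $R^2$ and $\sup_{\Omega\cap B(\bar x,4R)}h$, respectively. Carleson's estimate [JK] bounds this supremum by $Ch(x)$. If $R$ is not small, use the global bound $\varphi\le C\delta^\alpha$.

**Lemma 4.1.** *Let $f,\Phi$ be bounded and let $\phi\in2^{\mathbb Z}$. Put*
$$S_\phi=\{\phi\le\varphi<2\phi\},\qquad\kappa_\phi=\sup_{S_\phi}\big(\delta^2\langle f\rangle_{2d}+\delta|\Phi|\big).$$
*The solution of $\Delta u_\phi=f1_{S_\phi}+\operatorname{div}(\Phi1_{S_\phi})$, $u_\phi|_\Gamma=0$, satisfies $|u_\phi|\le C\kappa_\phi\min(1,\varphi/\phi)$.*

*Proof.* By the maximum principle, $m:=\sup|u_\phi|=\sup_{S_\phi}|u_\phi|$. Fix $x\in S_\phi$ and let $B=2B_x$. By (4.1), $\delta\approx\delta(x)$ on $S_\phi\cap B$. So this set is covered by boundedly many balls $\frac12B_z$ centred in it.

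Let $u'$ solve the same equation in $B$, with zero data on $\partial B$. By the covering, $|u'|\le C\kappa_\phi$. The function $(|u_\phi-u'|-C\kappa_\phi)_+$, extended by zero outside $\Omega$, is subharmonic in $B$ and at most $m$. Since $|B\setminus\Omega|\ge c|B|$, the mean value inequality gives
$$|u_\phi(x)|\le(1-c)m+2C\kappa_\phi.$$
Hence $m\le C\kappa_\phi$. In $\{\varphi<\phi\}$, compare the harmonic functions $\pm u_\phi$ with the superharmonic function $m\varphi/\phi$. $\square$

**Lemma 4.2.** *Let $q<\infty$ and $w\in\{\varphi,p\}$. Then*
$$\delta|\nabla\varphi|+\delta^2\langle\nabla^2\varphi\rangle_q\le C_q\varphi,\qquad \delta|\nabla p|+\delta^2\big(\langle\nabla^2p\rangle_q+\langle\nabla v\rangle_q^2\big)\le C_qK_r(\varphi+r), \tag{4.2}$$
$$|\nabla w|\le CM^2,\qquad[\nabla w]_{C^{1/4}(\Omega)}\le CM^2\mathcal B^{1/2}, \tag{4.3}$$
$$\langle\nabla^2w\rangle_q+\langle\nabla v\rangle_q^2\le C_qM^2\mathcal B^{1/2}\delta^{-3/4}. \tag{4.4}$$

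*Proof.* Test $-\Delta p=|\nabla v|^2-\frac12|\omega|^2$ against a cutoff in $B_x$. By (4.1) and the boundedness of $\omega$, the mean of $|\nabla v|^2$ on $\frac78B_x$ is at most $CK_r(\varphi+r)/\delta^2$. The interior $W^{1,q}$ estimate for $\Delta v=\operatorname{div}\omega$ gives the same bound for every $L^q$ average of $|\nabla v|^2$ on $\frac34B_x$. Interior $W^{2,q}$ estimates now give (4.2). Taking $r=0$ gives $|\nabla w|\le CM^2$.

Let $R=c\mathcal B^{-2}$. Then $HR^{1/4}\le1$ and $R|\Delta w|\le C$. So at scale $R$ the boundary is uniformly $C^{1,1/4}$. The interior and boundary $C^{1,1/4}$ estimates [GT, §8.11] bound the $C^{1/4}$ seminorm of $\nabla w$ by $CM^2R^{-1/4}$ for points at distance at most $cR$. For other pairs, use the bound on $|\nabla w|$. This proves (4.3).

Finally, the $L^q$ averages of $|\Delta w|$ and $|\nabla v|^2$ on $\frac34B_x$ are at most
$$C_q\min(\mathcal B^2,M^2/\delta)\le C_qM^2\mathcal B^{1/2}\delta^{-3/4}.$$
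Apply the $W^{2,q}$ estimate to $w$ minus its first-order Taylor polynomial at $x$, and use (4.3). This gives (4.4). $\square$

These bounds are polynomial in $M$. The key point is that the next one is only logarithmic.

**Proposition 4.3.** *For $0<r\le1/2$,*
$$|D_t\varphi|+\frac{|D_tp|}{K_r}\le C(\varphi+r)\gamma_r,\qquad\gamma_r:=b\log\frac{M\mathcal B}b+\log\frac1r .$$

*Proof.* For $w\in\{\varphi,p\}$, the function $u=D_tw$ vanishes on $\Gamma$. Commuting $D_t$ with $\Delta$ gives
$$\Delta u=f+\operatorname{div}\Phi,\qquad\Phi_i=\omega_{ij}\partial_jw, \tag{4.5}$$
where $f=2\partial_iv_j\partial_{ij}\varphi$ if $w=\varphi$, and $f=4\partial_iv_j\partial_{ij}p+2\operatorname{tr}(\nabla v)^3$ if $w=p$.

Let $K=1$ in the first case and $K=K_r$ in the second. Put $\psi(s)=\min(s+r,Ms)\ge s$. Using (4.2) both with $r$ and with $0$, we get
$$\delta|\Phi|\le CK\psi(\varphi),\qquad\delta^2\langle f\rangle_{2d}\le CK\psi(\varphi)\langle\nabla v\rangle_{4d}.$$
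Here $\langle\nabla v\rangle_{4d}\le b$, and also $\langle\nabla v\rangle_{4d}\le C(M\varphi)^{1/2}/\delta\le CM^{3/2}\varphi^{-1/2}$. Moreover (4.4) gives $\delta^2\langle f\rangle_{2d}\le CM^2\mathcal B^{3/2}(M\varphi)^{5/4}$. Hence $\kappa_\phi\le CK\psi(\phi)(1+m_\phi)$, where
$$m_\phi=\min\big\{b,\ M^4\mathcal B(\mathcal B^2\phi)^{-1/2},\ M^4\mathcal B(\mathcal B^2\phi)^{1/4}\big\}.$$
Both tails decay geometrically, so $\sum_\phi m_\phi\le Cb\log(M\mathcal B/b)$. We also have
$$\psi(\phi)\min(1,\varphi/\phi)\le(\varphi+r)\min(1,M\phi/r),\qquad\sum_{\phi\le C}\min(1,M\phi/r)\le C\log(M/r).$$
Now write $u=\sum_\phi u_\phi$ and apply Lemma 4.1. $\square$

**Lemma 4.4.** *Under (T), $a\ge cM^{-C}$.*

*Proof.* Only the case $\omega=0$ needs proof. Then $-\Delta p=|\nabla v|^2$, so $p$ is nonnegative and superharmonic.

Let $\bar v$ be the mean velocity. The norm $\|v-\bar v\|_{L^2}$ is conserved, and it is nonzero because $a>0$ initially. The weighted Poincaré inequality $\|v-\bar v\|_{L^2}\le C\|\delta\nabla v\|_{L^2}$ holds on $\Omega_0$ [BS] and is transported to $\Omega_t$ by $X(t)$. Thus $\int p=\int\varphi|\nabla v|^2\ge c$.

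By (4.3), $p\ge c$ on some ball of radius $cM^{-2}$. The mean value inequality along chains of $O(\log M)$ balls then gives $p\ge cM^{-C}$ on $\{\delta\ge cM^{-3}\}$.

Take a dyadic $\phi_0\approx cM^{-2}$. Split $\varphi=\varphi_1+\varphi_2$, where $-\Delta\varphi_2=1_{\{\varphi<\phi_0\}}$ and $\varphi_2|_\Gamma=0$. Lemma 4.1, with $\kappa_\phi\le4M^2\phi^2$, gives $\varphi_2\le\varphi/2$ if $c$ is small.

So $\varphi/2\le\varphi_1\le C$, and $\varphi_1$ is harmonic in $\{\varphi<\phi_0\}$. On the complement of this set $\delta\ge cM^{-3}$. The maximum principle gives $p\ge cM^{-C}\varphi_1\ge cM^{-C-1}\delta$. $\square$

## 5. Uniform control of the pressure gradient

**Proposition 5.1.** *$M$ is bounded on $[0,T)$.*

*Proof.* Define
$$\Lambda_r(t)=\sup_{\Omega_t}\Big|\log\frac{\varphi+r}{\delta+r}\Big|+\log K_r .$$
Then $\Lambda_r\le\Lambda_0$ and $\log M\le C+\Lambda_0$. Differentiate $\log\frac{\varphi+r}{\delta+r}$ and $\frac p{\varphi+r}$ along trajectories. Proposition 4.3 and Gronwall's inequality give
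$$\Lambda_r(t)\le\Lambda_r(s)+C\int_s^t\gamma_r\qquad(s<t). \tag{5.1}$$

We claim that at each time
$$\Lambda_0\le\Lambda_r+CM^6\mathcal B^{1/2}r^{1/8}\qquad\text{if }M^6\mathcal B^{1/2}r^{1/8}\le c. \tag{5.2}$$
Where $\delta\ge\sqrt r/2$, adding $r$ changes $\delta$ and $\varphi$ by a factor $1+O(M\sqrt r)$, which is acceptable.

If $\delta(z)<\sqrt r/2$, put $x=\bar z-\sqrt r\,n(\bar z)$. Then $\delta(x)=\sqrt r(1+O(Hr^{1/8}))$. By (4.3), for $w\in\{\varphi,p\}$, both $w(z)/\delta(z)$ and $w(x)/\delta(x)$ equal
$$-\partial_nw(\bar z)+O(M^2\mathcal B^{1/2}r^{1/8}).$$
Since $\varphi/\delta\ge1/M$ and $|p|/\delta\le M^2$, the claim follows.

Fix $t_0<t^*<T$ with $T-t_0\le1$. Set
$$\bar M=\sup_{[0,t^*]}M,\qquad A=\bar M+\int_0^{t^*}\mathcal B .$$
Lemmas 2.1 and 4.4 give $\log A\le C\log\bar M$. From $\log x\le x$ we get
$$b\log(M\mathcal B/b)\le2b\log A+\mathcal B/A.$$

Let $t\in(t_0,t^*]$ and $\tau_j=2^{-j}(t-t_0)$. For $j\ge1$ choose $t_j\in[t-2\tau_j,t-\tau_j]$ with $\mathcal B(t_j)\le A/\tau_j$. Apply (5.2) at $t_j$ and (5.1) on $[t_{j-1},t_j]$, both with $r=c(\tau_j/A)^{56}$. This gives
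$$\Lambda_0(t_j)\le\Lambda_0(t_{j-1})+C\int_{t_{j-1}}^{t_j}\Big(b\log A+\frac{\mathcal B}A\Big)+C\tau_j\log\frac A{\tau_j}.$$
Sum over $j$. The function $\Lambda_0$ is lower semicontinuous, being built from suprema of continuous functions along trajectories. Since $b\ge1$, we obtain
$$\Lambda_0(t)\le\Lambda_0(t_0)+C+C\log\bar M\int_{t_0}^Tb .$$
Choose $t_0$ so that $C\int_{t_0}^Tb\le1/2$. Then $\log\bar M\le C(t_0)+\frac12\log\bar M$, uniformly in $t^*$. $\square$

By Lemmas 2.1, 4.2 and 4.4, we now have
$$a\ge c,\qquad|\nabla p|\le C,\qquad\mathcal B\in L^1(0,T).$$
On $\Omega_0$ define
$$F=\nabla X,\qquad P=p\circ X,\qquad Y=-(\nabla p)\circ X=X_{tt}+ge_d .$$

**Proposition 5.2.** *For $0<t-s\le1/2$,*
$$\|(F,Y)(t)-(F,Y)(s)\|_{L^\infty}\le C\int_s^t\mathcal B+C(t-s)\log\frac1{t-s}. \tag{5.3}$$

*Proof.* For $F$ this follows from $|F_t|\le Cb$. To treat $Y$, let $u=D_tp$. We first show
$$|u(x)-u(x')|\le Cr\big(\mathcal B+\log\tfrac1r\big)\qquad\text{for }|x-x'|\le r\le\tfrac12. \tag{5.4}$$
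Proposition 4.3 gives $|u|\le C(\delta+r)(\mathcal B+\log\frac1r)$. This settles the case $\delta(x)\le4r$.

Otherwise use (4.5) in $\frac12B_x$, where $\delta\langle f\rangle_{2d}\le Cb$ and $|\Phi|\le C$. The Newtonian potential of $f$ is $Cb$-Lipschitz, and that of $\operatorname{div}\Phi$ is log-Lipschitz. The harmonic remainder is controlled by the bound on $|u|$. This proves (5.4).

Given $y\in\overline\Omega_0$ and small $r$, choose $0\le\chi\in C_c^\infty(\Omega_0\cap B(y,r))$ with $\int\chi=1$ and $|\nabla\chi|\le Cr^{-d-1}$. By (4.3),
$$\Big|Y(t,y)-\int\chi Y(t)\Big|\le C\mathcal B(t)^{1/2}r^{1/4}.$$
We have $Y_t=((\nabla v)^T\nabla p-\nabla u)\circ X$. Change variables to $\Omega_t$, subtract the constant $u(X(t,y))$ from $u$, and integrate by parts. By (5.4), $|\int\chi Y_t|\le C(\mathcal B+\log\frac1r)$. Hence, for $s'<t'$,
$$\|Y(t')-Y(s')\|_\infty\le Cr^{1/4}\big(\mathcal B(s')+\mathcal B(t')\big)^{1/2}+C\int_{s'}^{t'}\big(\mathcal B+\log\tfrac1r\big).$$

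Let $\tau_j=2^{-|j|}(t-s)$ for $j\in\mathbb Z$. Since $\mathcal B\in L^1$, there are times $t_j$ increasing from $s$ to $t$ with $t_{j+1}-t_j\le C\tau_j$ and $\mathcal B(t_j)\le C/\tau_j$. Apply the last estimate on $[t_j,t_{j+1}]$ with $r=c\tau_j^6$, and sum over $j$. $\square$

Thus $F$ and $Y$ converge uniformly as $t\to T$. In particular they are equicontinuous in $y$.

## 6. An elliptic estimate

Write $\operatorname{sk}A=A-A^T$. The Lagrangian equations are
$$\det F=1,\qquad F^TY+\nabla P=0,\qquad\partial_t\operatorname{sk}(F^TF_t)=0. \tag{6.1}$$
The last one holds because $F^TF_{tt}=-F^T(\nabla^2p)F$ is symmetric. If $\nu$ is the outer normal of $\Omega_0$, then on $\Gamma_0$
$$P=0,\qquad F^{-T}\nu=\lambda Y,\qquad\lambda=|F^TY|^{-1}\in[c,C]. \tag{6.2}$$
The sign in (6.2) is the Taylor condition. For a vector field $\zeta$ and a scalar $\rho$, set
$$\mathcal L_t(\zeta,\rho)=\Big(\operatorname{tr}(\nabla\zeta\,F^{-1}),\ \operatorname{sk}(F^T\nabla\zeta),\ (\nabla\zeta)^TY+\nabla\rho\Big).$$

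**Lemma 6.1.** *Let $l\ge0$ and $1<q<\infty$. If $\rho|_{\Gamma_0}=0$, then uniformly in $t<T$,*
$$\|(\zeta,\rho)\|_{W^{l+1,q}}\le C\sum_{|\alpha|=l}\|\mathcal L_t(\partial^\alpha\zeta,\partial^\alpha\rho)\|_{L^q}+C\|(\zeta,\rho)\|_{W^{l,q}}.$$

*Proof.* First take $F,Y$ constant and $(\zeta,\rho)$ of bounded support, in the whole space or in a half-space satisfying (6.2). In the variable $x=Fy$, the components of $\mathcal L$ are equivalent to $\operatorname{div}\zeta$, $\operatorname{curl}\zeta$ and $\nabla w$, where $w=\zeta\cdot Y+\rho$.

In the whole space, use the div–curl estimate
$$\|\nabla^{l+1}\zeta\|_{L^q}\le C\|\nabla^l(\operatorname{div}\zeta,\operatorname{curl}\zeta)\|_{L^q}.$$

In the half-space, $Y$ is normal to the boundary in the variable $x$. So $\zeta'=\zeta-wY/|Y|^2$ is tangent to the boundary, because $\zeta'\cdot Y=-\rho$. The div–curl estimate holds for such fields. For $l=0$ this follows by reflection. For $l>0$, differentiate tangentially and recover normal derivatives from the divergence and curl. This controls $\zeta'$ and $w$, hence $\zeta$ and $\rho$.

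In general, use a partition of unity, flatten the smooth boundary $\Gamma_0$, and freeze the coefficients. No derivative falls on $F$ or $Y$. By equicontinuity, a single partition makes the top-order errors small enough to absorb for every $t$. $\square$

## 7. Regularity in time

Here $\|\cdot\|$ and $\|\cdot\|_\Gamma$ are the $L^2$ norms on $\Omega_0$ and $\Gamma_0$, and $\Delta_hf(t)=f(t)-f(t-h)$.

**Proposition 7.1.** *For every $k$, $\partial_t^k(X-y)$ is bounded in $H^1(\Omega_0)$ on $[0,T)$.*

*Proof.* Fix $k\ge1$, and put $m=k+3$ and $L=dm+1$. Constants may depend on $k$.

We use the classical characterization of Hölder spaces by differences [DL, Ch. 2]. Let $f$ be $L^2$-valued on $[0,t]$, with $T/2\le t<T$. Let $0<\sigma<m$ have fractional part in $[\frac14,\frac34]$, and let $h_0\le1$. Then
$$\sup\|\Delta_h^i\partial_t^jf\|\le Ch^{\sigma-j}\|f\|_{C^\sigma}\qquad(m\le i\le L,\ j<\sigma), \tag{7.1}$$
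$$\|f\|_{C^\sigma}\le C\sup_{h\le h_0}h^{-\sigma}\sup\|\Delta_h^Lf\|+Ch_0^{-\sigma}\sup\|f\|. \tag{7.2}$$
The unlabelled suprema are over all times at which the expression is defined.

**Parameters.** Let $\varepsilon\in(0,1)$ be small; it is fixed at the end. Choose $h_0\le\min(\frac13,\frac T{4L})$ with
$$\int_{T-2Lh_0}^T\mathcal B+h_0\log\frac1{h_0}\le\varepsilon .$$
Put $t_0=T-\varepsilon h_0^{k+1}$. On $[t_0,T)$ define
$$\sigma(t)=k+\tfrac34-(t-t_0)/\varepsilon\in[k+\tfrac14,k+\tfrac34].$$
For $t^*\in(t_0,T)$ let
$$\bar N=\sup_{t_0\le t\le t^*}\Big(\|X-y\|_{C^{\sigma(t)+2}([0,t];L^2)}+\|F-I\|_{C^{\sigma(t)}([0,t];L^2)}\Big)<\infty .$$
We bound $\bar N$ independently of $t^*$. Constants $C_0$ may depend on $\varepsilon$, but not on $t^*$ or $h$.

Fix $h\le h_0$. For $t\in[t_0,t^*]$ put
$$\xi=\Delta_h^LX,\qquad\mathcal N=\bar Nh^{\sigma(t)},\qquad\Theta=\int_{t-Lh}^t\mathcal B+h\log\frac1h,\qquad\gamma=\frac\Theta h+\sum_{j=0}^Lb(t-jh).$$
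Then $h\le\Theta\le\varepsilon$. By (5.3), $F$ and $Y$ vary by $O(\Theta)$ in $L^\infty$ on $[t-Lh,t]$.

Call $Z=\Delta_h^iX(s)$, or a component of it, *high* if $m\le i\le L$ and $s\le t$. By (7.1) and the trace inequality $\|f\|_\Gamma^2\le C\|f\|\|f\|_{H^1}$, a high $Z$ satisfies
$$h^{-2}\|Z\|+h^{-1}\|Z_t\|+\|Z_{tt}\|+\|\nabla Z\|+h\|\nabla Z_t\|+h^{-1}\|Z\|_\Gamma+\|Z_t\|_\Gamma\le C\mathcal N. \tag{7.3}$$

**Step 1: differencing the equations.** The discrete Leibniz rule writes $\Delta_h^L$ of a product as a sum of products of time-shifted differences, whose orders add up to $L$. With at most $d$ factors, one of them has order at least $m$. In this step $O(\cdot)$ refers to $L^2(\Omega_0)$.

Apply $\Delta_h^L$ to $F^TY+\nabla P=0$. In each mixed term, put a high factor in $L^2$; the other factor is at most $C\Theta$ in $L^\infty$. Removing the time shifts from the two remaining terms costs the same. Thus
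$$F^T\xi_{tt}+(\nabla\xi)^TY+\nabla\Delta_h^LP=O(\Theta\mathcal N). \tag{7.4}$$

Next apply $\Delta_h^L$ to $\det F=1$. For each $i$,
$$\det(\nabla Z_1,\dots,\nabla Z_d)=\operatorname{div}(Z_iG_i),$$
where the cofactor vector $G_i$ is divergence free and multilinear in the other gradients. In each term, choose $i$ so that $Z_i$ has the highest order. The $d$ terms with all differences on one factor give $\operatorname{div}(F^{-1}\xi)$, up to time shifts. Hence
$$\operatorname{div}\Big(F^{-1}\xi+\sum ZG\Big)=0. \tag{7.5}$$
Here the sum is finite, each $Z$ is high, $\operatorname{div}G=0$, $|G|\le C\Theta$ and $|G_t|\le C\gamma$. It follows that
$$\operatorname{tr}(\nabla\xi\,F^{-1})=O(\Theta\mathcal N). \tag{7.6}$$
Differentiate (7.5) in time and put $Q=(F^{-1})_t\xi+\sum(Z_tG+ZG_t)$. Then
$$\operatorname{div}(F^{-1}\xi_t+Q)=0,\qquad\|Q\|+h\|Q\|_\Gamma\le C\gamma h^2\mathcal N. \tag{7.7}$$

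Finally, integrate $\Delta_h^{L-1}\operatorname{sk}(F^TF_t)=0$ over $[t-h,t]$. Consider a term with $i$ differences on $F^T$, and note that $L-1\ge2m$.

* If $i\ge m$, its integral is $O(\mathcal N\int_{t-Lh}^tb)$.
* If $1\le i<m$, the other factor is high, and the term is $O(\Theta\mathcal N/h)$.
* If $i=0$, the term equals $F(t)^T\Delta_h^{L-1}F_t(s)+O(\Theta\mathcal N/h)$.

Therefore
$$\operatorname{sk}(F^T\nabla\xi)=O(\Theta\mathcal N). \tag{7.8}$$

**Step 2: the energy.** Let $\bar Y=h^{-2}\Delta_h^2X+ge_d$, which is a weighted average of $Y$ over $[t-2h,t]$. Let $\bar\lambda$ be the average of $\lambda$ over $[t-h,t]$. Then
$$|\bar Y-Y|+h|\bar Y_t|+h^2|\nabla\bar Y|\le C\Theta,\qquad|\bar\lambda-\lambda|+h|\bar\lambda_t|\le C\Theta .$$
Put $\Pi=\Delta_h^LP+\xi\cdot\bar Y$. By (7.3) and (7.4),
$$\|F^T\xi_{tt}+\nabla\Pi\|\le C\Theta\mathcal N,\qquad\|\nabla\Pi\|\le C\mathcal N,\qquad\Pi=\xi\cdot\bar Y\ \text{ on }\Gamma_0. \tag{7.9}$$
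Using (7.7), (6.2) and (7.3), we compute
$$\begin{aligned}\int_{\Omega_0}\nabla\Pi\cdot F^{-1}\xi_t&=\int_{\Gamma_0}\Pi\,\nu\cdot(F^{-1}\xi_t+Q)-\int_{\Omega_0}\nabla\Pi\cdot Q\\&=\int_{\Gamma_0}\lambda(\xi\cdot\bar Y)(\xi_t\cdot Y)+O(\gamma h^2\mathcal N^2)\\&=\frac12\frac d{dt}\int_{\Gamma_0}\bar\lambda(\xi\cdot\bar Y)^2+O(\gamma h^2\mathcal N^2).\end{aligned}$$
Pair $F^T\xi_{tt}+\nabla\Pi$ with $F^{-1}\xi_t$. We find that
$$E=\|\xi_t\|^2+\int_{\Gamma_0}\bar\lambda(\xi\cdot\bar Y)^2\qquad\text{satisfies}\qquad E'\le C\gamma\bar N^2h^{2\sigma(t)+2}.$$

The choice of parameters gives
$$\int_{t_0}^T\Big(\gamma-\log\frac1h\Big)\le C\varepsilon,\qquad\int_{t_0}^t h^{2\sigma(s)}\log\frac1h\,ds\le\frac\varepsilon2h^{2\sigma(t)}.$$
Also $h^{\sigma(s)}\le h^{\sigma(t)}$ for $s\le t$, and $E(t_0)\le C_0h^{2L}$ by smoothness. Hence
$$\|\xi_t(t)\|\le(C_0+C\sqrt\varepsilon\bar N)h^{\sigma(t)+1}.$$
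At times before $t_0$ we have $\|\xi_t\|\le C_0h^L$, and $\|X_t\|$ is bounded. So (7.2), applied to $X_t$, gives
$$\|X-y\|_{C^{\sigma(t)+2}([0,t];L^2)}\le C_0+C\sqrt\varepsilon\bar N. \tag{7.10}$$

**Step 3: the gradient.** By Poincaré's inequality and (7.9),
$$\|\Delta_h^LP\|\le C(\|\nabla\Pi\|+\|\Pi\|_\Gamma+\|\xi\|)\le C\|\xi_{tt}\|+C\Theta\mathcal N .$$
Apply Lemma 6.1 with $l=0$ and $q=2$ to $(\xi,\Delta_h^LP)$. By (7.4), (7.6), (7.8) and (7.10),
$$\|\Delta_h^LF\|=\|\nabla\xi\|\le C\|\xi_{tt}\|+C\Theta\mathcal N\le(C_0+C\sqrt\varepsilon\bar N)h^{\sigma(t)}.$$
Moreover $\|F-I\|\le C_0+(T-t_0)\bar N$ on $[0,t^*]$, and $h_0^{-\sigma}(T-t_0)\le\varepsilon$. Apply (7.2) to $F-I$ and add (7.10). The result is
$$\bar N\le C_0+C\sqrt\varepsilon\,\bar N .$$
Fix $\varepsilon$ so that $C\sqrt\varepsilon\le1/2$, and let $t^*\to T$. $\square$

## 8. Regularity in space and conclusion

Let $|\cdot|_l$ be the norm of $H^l\cap W^{l,2d}(\Omega_0)$. We show by induction on $l\ge0$ that $|X-y|_{l+1}$ is bounded on $[0,T)$. For $l=0$ this follows from Proposition 7.1 and the boundedness of $F$.

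Let $l\ge1$ and $T/2\le t^*<T$, and put $N=\sup_{[0,t^*]}|X-y|_{l+1}$. By the Gagliardo–Nirenberg inequalities there is $\theta\in(0,1)$ with
$$|f|_l+\|f\|_{W^{l,\infty}}\le C\|f\|_{L^2}^\theta|f|_{l+1}^{1-\theta}.$$
Extend $X-y$ in time by higher-order reflection, and decompose it dyadically in time frequency. For any fixed $k$, the $j$-th piece is $O(2^{-jk})$ in $L^2$ by Proposition 7.1, and is $O(N)$ in $|\cdot|_{l+1}$. Taking $k\theta>2$, we obtain on $[0,t^*]$
$$|\partial_t^i(X-y)|_l+\|\partial_t^i(X-y)\|_{W^{l,\infty}}\le\mathcal R:=C(1+N^{1-\theta}),\qquad i\le2. \tag{8.1}$$

Apply $\partial^\alpha$, $|\alpha|=l$, to (6.1). By the induction hypothesis, derivatives of $F$ of orders $1,\dots,l-1$ are bounded in $|\cdot|_0$, and those of order at most $l-2$ are bounded in $L^\infty$. Each product has at most two differentiated factors of order $l-1$. With (8.1), it follows that every product not containing $\partial^\alpha F$ or $\partial^\alpha F_t$ is $O(\mathcal R)$ in $|\cdot|_0$.

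So the first and third components of $\mathcal L_t(\partial^\alpha X,\partial^\alpha P)$ are $O(\mathcal R)$. For the second component, $\operatorname{sk}(F^TF_t)=\operatorname{sk}\nabla v(0)$ gives
$$\partial_t\operatorname{sk}(F^T\partial^\alpha F)=\operatorname{sk}(F_t^T\partial^\alpha F)-\operatorname{sk}\big((\partial^\alpha F)^TF_t\big)+O(\mathcal R).$$
Also $|P-P(0)|_l\le C\mathcal R$, by (6.1) and Poincaré's inequality. Lemma 6.1, applied to $(X-y,P-P(0))$ with $q=2$ and $q=2d$, yields
$$|X(t)-y|_{l+1}\le C\mathcal R+C\int_0^tb\,|X-y|_{l+1}.$$
Gronwall's inequality gives $N\le C(1+N^{1-\theta})$. So $N$ is bounded independently of $t^*$, which completes the induction.

The same interpolation now bounds all mixed derivatives of $X$. Thus $X$ extends smoothly to $[0,T]$, and so does $P$ by (6.1). The map $X(T)$ is bi-Lipschitz and $a(T)\ge c$. This proves the theorem for the droplet. $\square$

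## 9. The layer

**Section 2.** The energy $\|v\|_{L^2}^2+g\|\eta-1\|_{L^2}^2$ is conserved. With (G), this bounds $\|v\|_{L^2}$ and gives $2d_0\le\eta\le C$ for some $d_0>0$.

On graphs of bounded slope, intrinsic and Euclidean distances are comparable. So $X(t)|_{\Gamma_0}$ is uniformly bi-Lipschitz, and the surfaces are uniformly $C^1$ as before. In Lemma 2.1 we now have $an=X_{tt}+ge_d$. The constant $ge_d$ cancels in $m(y)-m(y')$.

**Sections 3–5.** Work in the doubled domain $\{|x_d|<\eta\}$. Extend $v_d$ oddly, and extend $p$ and the other components of $v$ evenly. Then $v$ is Lipschitz and divergence free, and $\|\omega\|_\infty$ is unchanged. Define $\delta$ and $\varphi$ on this domain. Dirichlet problems are solved among bounded functions, for which the maximum principle holds because the domain lies in a slab. There are three changes.

1. *Proposition 3.2.* The reflected vorticity may jump across the bottom, so restrict the supremum in $W$ to pairs in the original $\Omega_t$. The estimates (3.2) remain valid for such pairs. Indeed, the Newtonian potential of a density that is $C^{1/2}$ on each side of a hyperplane is $C^{2,1/2}$ on each side [GT, §4.4]. The logarithmic estimate also persists, because the kernels have mean zero on hemispheres.

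2. *The pressure.* Let $\Psi(x_d)$ be smooth and even, zero near $0$, and equal to $g|x_d|$ for $|x_d|\ge d_0$. Replace $p$ by $\tilde p=p+g|x_d|-\Psi$, also in the definitions of $M$ and $K_r$. Then $\tilde p=p$ near the surface, $\partial_d\tilde p=0$ on the bottom, and
$$-\Delta\tilde p=|\nabla v|^2-\tfrac12|\omega|^2+\Psi''.$$
The bounded term $\Psi''$ does not affect Lemma 4.2. Equation (4.5) holds across the bottom, since $\partial_du=\Phi_d$ there. For $w=\tilde p$ it gains the source $2\Psi''\partial_dv_d-v_d\Psi'''=O(b)$. This contributes at most $Cb\varphi$ to $u$, so Propositions 4.3 and 5.1 are unchanged. In Proposition 5.2, $-(\nabla\tilde p)\circ X$ differs from $Y$ by a smooth function of $X_d$. Since $|\partial_tX_d|\le Cb$, (5.3) holds.

3. *Lemma 4.4.* If $\omega=0$, the even extension of the original $p$ is superharmonic and nonnegative. The function $p+g|x_d|$ is also superharmonic, so $p\ge g(2d_0-|x_d|)$ for $|x_d|\le2d_0$. Start the chains of balls from the slab $|x_d|\le d_0$. The rest of the proof is unchanged.

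**Sections 6–8.** Work in the original $\Omega_0$, which has uniformly smooth boundary and bounded depth. The partition of unity, trace, Poincaré and Gagliardo–Nirenberg arguments all apply there.

In Lemma 6.1, add the condition $\zeta_d=0$ on the bottom. Both $\xi$ and $X-y$ satisfy it. At a bottom point the frozen matrix $F$ preserves the plane $\{y_d=0\}$. So the div–curl estimate for tangent fields applies directly to $\zeta$, and the third component of $\mathcal L$ then controls $\nabla\rho$.

Finally, the vector field in (7.5) is tangent to the bottom. Indeed, $X_d$ vanishes there, so $Z_d$ and its horizontal derivatives vanish there too. Hence $Z_iG_i\cdot e_d=0$ on the bottom for every $i$. The integration by parts in Step 2 of §7 therefore produces no bottom term.

This completes the proof of the theorem. $\square$
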